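# L²-signatures and homology cobordism beyond amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cha and Orr proved that L²-Betti numbers and L²-signature defects over a group $G$ are invariants of $R\Gamma$-homology cobordism when $G$ is amenable and $\ker(G\to\Gamma)$ lies in Strebel's class $D(R)$. We extend this to large classes of non-amenable groups. For example, $\Gamma$ may be any 3-manifold group and the kernel any residually poly-torsion-free-abelian group, with no condition on the extension. We also show that amenability cannot simply be deleted: the theorem fails for a (torsion-free locally nilpotent)-by-free group. This group disproves Jaikin-Zapirain's conjecture that all locally indicable groups are Lewin groups.

## 1. Introduction

Groups are countable, manifolds are compact, connected and oriented, and $k$ is $\mathbb Q$ or $\mathbb F_p$. An X-by-Y group has a normal subgroup of type X with quotient of type Y. PTFA means poly-torsion-free-abelian.

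A group $N$ lies in $D(R)$ if a map of projective $RN$-modules is injective whenever it is injective on coinvariants [St]. The class $D(\mathbb Q)$ consists of the locally indicable groups [HS].

Say that a homomorphism $G\to\Gamma$ has **property CO over $k$** if the following two statements hold.

**(CO1)** Let $C$ be a bounded below $\mathbb ZG$-chain complex with $C_i$ finitely generated and free for $i\le m$. If $H_i(k\Gamma\otimes C)=0$ for $i\le m$, then $\dim_{\mathcal NG}H_i(\mathcal NG\otimes C)=0$ for $i\le m$.

**(CO2)** Let $W$ be a cobordism over $G$ between closed manifolds $M,M'$ which is a $k\Gamma$-homology cobordism. Then $M$ and $M'$ have the same L²-Betti numbers over $G$. In dimensions $4l-1$ they also have the same L²-signature defect $\rho^{(2)}$.

### Known results

The main theorem of Cha and Orr [CO, Theorems 6.6 and 7.1] says that CO holds if $G$ is amenable and $\ker(G\to\Gamma)\in D(k)$. They allow any commutative coefficient ring, which reduces to this case (Remark 2.3).

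The later extensions known to me concern $\Gamma=1$.

* For amenable $G\in D(k)$ and complexes of finitely generated free modules, Cha [C] proved
$$\dim_{\mathcal NG}H_i(\mathcal NG\otimes C)\le\dim_kH_i(k\otimes C).\tag{1}$$
* Approximation gives the result for residually finite-$p$ groups [BLLS] and for residually (amenable and locally indicable) groups [FL, J].
* A locally indicable group is *Lewin* if each of its crossed products over a division ring has a Hughes-free division ring of fractions that is universal. Here *universal* means that it gives every matrix the largest rank attained over any division ring. By [JL], Lewin groups satisfy (1). Free-by-cyclic groups [J] and locally indicable 3-manifold groups [SP] are Lewin.

Jaikin-Zapirain conjectured that every locally indicable group is Lewin [J, Conjecture 1]; see also [SP]. This would remove amenability from the Cha–Orr theorem for $\Gamma=1$ and $k=\mathbb Q$.

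### New results

For a group $S$, put $\gamma_kS=\ker(S\to H_1(S;k))$ and $S_j=\gamma_{\mathbb Q}^{\,j}\gamma_k^{\,j}S$. The $S_j$ form a descending sequence of characteristic subgroups. Call $S$ **residually $k$-solvable** if $\bigcap_jS_j=1$. For $k=\mathbb Q$ this means residually PTFA. For $k=\mathbb F_p$ the class also contains all residually finite-$p$ groups and all solvable $p$-groups of finite exponent.

Let $\mathcal C$ be the smallest class that contains the free groups and is closed under directed unions and under extensions with amenable quotient. It contains all amenable groups and Linnell's class. It therefore contains all 3-manifold groups [FL, KL].

**Theorem A.** *Let $G\to\Gamma$ have kernel $N$. It has property CO over $k$ in each of the following cases.*

*(a) $N$ is residually $k$-solvable and $\Gamma\in\mathcal C$.*

*(b) There are subgroups $S\lhd K\le N$, with $K\lhd G$, such that $S$ is residually $k$-solvable, $K/S$ is locally free, $G/K$ is amenable, and $N/K\in D(k)$.*

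*In case (b) with $\Gamma=1$, inequality (1) holds.*

The theorems of Cha–Orr and Cha quoted above are the case $K=1$ of (b). Case (b) gives (1) for all PTFA-by-free, free-by-free and surface-by-surface groups (with orientable surfaces).

These groups need not be residually amenable. Let a finitely generated free group $F$ map onto a non-amenable simple group $H$. Then every amenable quotient of $\mathbb Z[H]\rtimes F$ kills $[\mathbb Z[H],F]$.

Case (a) extends [CO, Theorem 7.2], which requires $\Gamma$ to be amenable.

**Corollary.** *Let $\Gamma\in\mathcal C$, for instance any 3-manifold group. Let $M$ be a closed manifold over $\Gamma$, and let $\pi^{(n)}$ be the Vogel–Cohn $k\Gamma$-local derived series of $\pi=\pi_1M$. For every $n\le\omega$, the L²-Betti numbers and the L²-signature defect of $M$ over $\pi/\pi^{(n)}$ are $k\Gamma$-homology cobordism invariants.*

We do not obtain the analogue for the $\mathbb Z_{(p)}$-coefficient series of [CO].

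The next theorem shows that "residually $k$-solvable" cannot be replaced by "amenable and in $D(k)$" in either case of Theorem A.

**Theorem B.** *There is a finitely generated group $G=N\rtimes F$, with $F$ free and $N$ torsion-free and locally nilpotent, that has the following properties.*

1. *Some $A\in M_{110}(\mathbb ZG)$ maps to the identity over $\mathbb ZF$ but has von Neumann rank at most $109$.*
2. *There is a smooth $\mathbb ZF$-homology cobordism over $G$ between closed 3-manifolds that have different $\rho^{(2)}$ and different $b_1^{(2)}$ over $G$.*
3. *For no division ring $\Delta$ does $\Delta G$ have a universal division ring of fractions.*

Both $N$ and $G$ are locally indicable, and both lie in $D(R)$ for every $R$ by the closure properties in [St]. So the Cha–Orr theorem fails without amenability, both for $\Gamma=1$ and for $\Gamma=F$. Part 3 disproves Jaikin-Zapirain's conjecture.

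Sections 2–4 prove Theorem A and the Corollary. Section 5 proves Theorem B and can be read independently.

## 2. Reduction to free quotients

Modules are left modules, and matrices act on row vectors from the right. We write $\operatorname{rk}_G$ for von Neumann rank and $\varepsilon$ for the augmentation to $k$. Basic properties of von Neumann dimension are taken from [Lü, Chapters 1 and 6]. Limits over $\Psi$ run along Følner sequences, so that $|\Psi q\,\triangle\,\Psi|/|\Psi|\to0$ for each $q$.

For $N\lhd G$, call the pair $(G,N)$ **local** if $\operatorname{rk}_GA=n$ for every $A\in M_n(\mathbb ZG)$ whose image over $k[G/N]$ is $cI$ with $c\in k^\times$.

If $(G,G)$ is local, then so is every pair $(G,N)$. In that case, multiplying on both sides by integer matrices also gives
$$\operatorname{rk}_GY\ge\operatorname{rk}_k\varepsilon(Y)\quad\text{for every matrix $Y$ over }\mathbb ZG.\tag{2}$$

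The main step is the following proposition, proved in Section 4.

**Proposition 2.1.** *If $S\lhd K$ is residually $k$-solvable and $K/S$ is locally free, then $(K,K)$ is local.*

We recall a standard formula. Suppose $K\lhd G$ and $G/K$ is amenable. Let $Y$ be a matrix over $\mathbb QG$ supported over a finite set $E\subset G/K$ containing $1$. It sends vectors supported over $\Psi\subset G/K$ to vectors supported over $\Psi E$. After choosing coset representatives, this restriction is a matrix $Y_\Psi$ over $\mathbb QK$. Then
$$\operatorname{rk}_GY=\lim_\Psi|\Psi|^{-1}\operatorname{rk}_KY_\Psi.\tag{3}$$

Indeed, a Hilbert $K$-module supported over $\Psi$ and contained in a Hilbert $G$-module $Z$ has dimension at most $|\Psi|\dim_GZ$. This follows by comparing diagonal coefficients of the two projections. Applying it to kernels and to images gives
$$|\Psi|\operatorname{rk}_GY\le\operatorname{rk}_KY_\Psi\le|\Psi E|\operatorname{rk}_GY.$$

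**Lemma 2.2.** *Let $K,N\lhd G$ with $G/K$ amenable. Then $(G,N)$ is local if either*

*(i) $N\le K$ and $(K,N)$ is local, or*

*(ii) $K\le N$, $(K,K)$ is local, and $N/K\in D(k)$.*

*Proof.* Let $A\in M_n(\mathbb ZG)$ map to $cI$. By (3), it suffices to show that $\operatorname{rk}_KA_\Psi=n|\Psi|$.

In case (i), the columns of $A_\Psi$ lying over $\Psi$ form a square matrix with image $cI$ over $k[K/N]$. This matrix has full rank.

In case (ii), $A$ acts on the free $k[N/K]$-module $k[G/K]^n$ and induces multiplication by $c$ on coinvariants. Hence it acts injectively. Thus $\varepsilon(A_\Psi)$ has rank $n|\Psi|$, and (2) for $K$ finishes the proof. ∎

*Proof of Theorem A, assuming Proposition 2.1.* We first show that $(G,N)$ is local. In case (b) this follows from Lemma 2.2(ii).

For (a), consider the class of groups $\Gamma$ such that $(G,N)$ is local for every $G\to\Gamma$ with residually $k$-solvable kernel $N$. It contains the free groups, by Proposition 2.1. It is closed under directed unions, since a matrix has finite support. It is closed under extensions with amenable quotient, by Lemma 2.2(i). So it contains $\mathcal C$.

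Next we deduce (CO1) by the chain contraction argument of [CO], which goes back to Vogel. Since $k\Gamma$ is free over $k[G/N]$, we may assume $\Gamma=G/N$. Choose a contraction of $k\Gamma\otimes C$ in degrees at most $m$. After multiplication by an integer $c$ invertible in $k$, it lifts to maps $D_i:C_i\to C_{i+1}$.

For $i\le m$, the endomorphism $\partial D+D\partial$ of $C_i$ reduces to $cI$. It is therefore injective on $\mathcal NG\otimes C_i$. It sends cycles into boundaries, so cycles and boundaries have the same finite dimension. This proves (CO1).

For (CO2), apply (CO1) to $(W,M)$ and $(W,M')$. The L²-Betti numbers of $M$, $W$ and $M'$ then agree. Up to dimension zero, the $\mathcal NG$-homology of $W$ comes from the boundary, so the L²-signature of $W$ vanishes. Also $H_*(W,M;k)=0$, whence $H_*(W,M;\mathbb Q)=0$ and the ordinary signature vanishes. So the signature defects agree.

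Finally, when $N=G$, applying (2) to the boundary matrices gives (1). ∎

*Proof of the Corollary.* Let $W$ be a $k\Gamma$-homology cobordism. Put $\Pi=\pi_1W$ and $G=\Pi/\Pi^{(n)}$. By definition, $\Pi^{(0)}=\ker(\Pi\to\Gamma)$ and each $\Pi^{(i)}/\Pi^{(i+1)}$ embeds in a $k$-vector space. So $\ker(G\to\Gamma)$ is residually $k$-solvable, and Theorem A(a) applies.

By the injectivity theorem [CO, Theorem 3.8], the corresponding quotients for the two ends of $W$ embed in $G$. Such embeddings preserve L²-Betti numbers and $\rho^{(2)}$. ∎

**Remark 2.3 (other coefficient rings).** Let $R\ne0$ be commutative. If some $x\in R$ has prime additive order $p$, take $k=\mathbb F_p$. Otherwise take $k=\mathbb Q$ and $x=1$. Then $R\otimes k\ne0$, so $R\Gamma$-acyclicity as in (CO1) implies $k\Gamma$-acyclicity.

Moreover $D(R)\subset D(k)$. It suffices to test square matrices over $kN$ with augmentation $I$. Up to a scalar, such a matrix lifts to $\mathbb ZN$ with integral augmentation $cI$, where $c\neq0$, and $c=1$ if $k=\mathbb F_p$. If $N\in D(R)$, the lift is injective on $(RN)^n$, hence on $(x\mathbb ZN)^n$, hence on $(kN)^n$.

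## 3. Dimensions and degenerations

A **dimension** on a countable ring $\Lambda$ assigns a number $\dim U\ge0$ to each submodule $U\le\Lambda^n$, subject to the following rules:

* $\dim\Lambda^n=n$;
* $\dim\bigcup U_j=\sup\dim U_j$ for increasing sequences;
* $\dim U=\dim UY+\dim(U\cap\ker Y)$ for every matrix $Y$.

On a commutative domain, the only dimension is rank over the fraction field. Indeed, a submodule of rank $d$ contains a copy of $\Lambda^d$ and projects injectively to $\Lambda^d$.

Suppose $f(u)=\theta(u)Y$, where $\theta$ is a dimension-preserving ring automorphism. Rank–nullity for $(v,v')\mapsto f(v)+v'$ on $V\oplus V'$ gives
$$\dim(V'+fV)-\dim V'=\dim V-\dim(V\cap f^{-1}V').\tag{4}$$
For $f=\mathrm{id}$ this is the modular law. Von Neumann dimension also satisfies (4). In the Hilbert setting, submodules are closed, and sums and images always mean their closures.

Versions of the next lemma are due to Elek [E] and Virili [V]. We include a proof in the generality needed here.

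**Lemma 3.1.** *Let $\Lambda*Q=\bigoplus_{q\in Q}\Lambda\tilde q$ be a crossed product with $Q$ amenable. Suppose $\Lambda$ has a dimension invariant under conjugation by the $\tilde q$. For $U\le(\Lambda*Q)^n$, let $U_\Psi$ be the set of its elements supported in $\Psi$. Then*
$$\dim U=\lim_\Psi|\Psi|^{-1}\dim_\Lambda U_\Psi\tag{5}$$
*is independent of the Følner sequence and defines a dimension on $\Lambda*Q$. If $u_1,\dots,u_a$ generate $U$, then*
$$\dim U=\lim_\Psi|\Psi|^{-1}\dim_\Lambda\sum_{q\in\Psi,\ i\le a}\Lambda\tilde qu_i.\tag{6}$$

*Proof.* Order $Q$ randomly, using independent uniform labels in $[0,1]$. For a $\Lambda$-submodule $V\le(\Lambda*Q)^n$, let $L_q(V)\le\Lambda^n$ consist of the $q$-coefficients of those elements of $V$ that are supported in $\{q':q'\preceq q\}$. If $V$ is supported in a finite set, rank–nullity gives
$$\dim V=\sum_q\dim L_q(V).$$

Put $d(U)=\mathbf E\dim L_1(U)$. The integrand is an increasing limit of functions of finitely many labels, so it is measurable. By invariance, $d(U)=\mathbf E\dim L_q(U)$ for all $q$.

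Suppose that $\Lambda$-submodules $V(\Psi)$ increase with the finite set $\Psi$ and have union $U$. Suppose also that $V(q\Psi)=\tilde qV(\Psi)$ and that $V(\Psi)\subset U_{\Psi E}$ for a fixed finite set $E$. We claim that $\dim V(\Psi)/|\Psi|\to d(U)$.

Taking expectations in the displayed sum gives $\dim V(\Psi)\le|\Psi E|\,d(U)$. Given $\eta>0$, monotone convergence provides a finite $\Psi_0\ni1$ with $\mathbf E\dim L_1(V(\Psi_0))\ge d(U)-\eta$. Each $q$ with $q\Psi_0\subset\Psi$ then contributes at least $d(U)-\eta$ to the expected sum for $V(\Psi)$. There are $(1-o(1))|\Psi|$ such $q$, which proves the claim.

The claim shows that the limits in (5) and (6) both equal $d(U)$. Applied to the family $U_\Psi Y$, it shows that $d$ inherits rank–nullity from $\Lambda$. Continuity follows from monotone convergence. ∎

In particular, for amenable $S$ the ring $kS$ has an $\operatorname{Aut}(S)$-invariant dimension. We note two compatibilities. By continuity, each needs checking only on finitely generated modules.

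* The dimension of $V\le(\mathbb QS)^n$ equals the von Neumann dimension of its closed span in $\ell^2(S)^n$. To see this, compare (6) with (3) for $K=1$.
* For $B\lhd S$, writing $kS=kB*(S/B)$ gives the same dimension. To see this, use (6) with Følner sets $\Theta\tilde\Psi\subset S$. Here $\Psi$ is a Følner set of $S/B$, and $\Theta$ is a sufficiently invariant Følner set of $B$ chosen after $\Psi$.

**Lemma 3.2.** *Let $S$ be amenable and $U\le(\mathbb QS)^n$. Let $\bar U\le(\mathbb F_pS)^n$ be the reduction of $U\cap(\mathbb ZS)^n$. Then $\dim\bar U=\dim U$.*

*Proof.* The integral points of $U_\Psi$ form a saturated lattice. Its reduction therefore has dimension $\dim_{\mathbb Q}U_\Psi$, and (5) gives $\dim\bar U\ge\dim U$. Reduction cannot increase the rank of a finite set of integer vectors. So (6) bounds the dimension of every finitely generated submodule of $\bar U$ by $\dim U$. ∎

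Now let $S$ be amenable and let $B\lhd S$ be abelian. Assume that $B$ is torsion-free if $k=\mathbb Q$, and an elementary abelian $p$-group if $k=\mathbb F_p$. Put $Q=S/B$. Let $J$ be the augmentation ideal of $kB$, and put $P=\bigoplus_jJ^j/J^{j+1}$.

Filter $kS$ by the ideals $J^jkS$. The associated graded ring is the skew group ring $P\rtimes Q$, whose degree zero part is $kQ$. Write $\operatorname{in}(u)$ for the initial form of a vector $u$, and $\operatorname{gr}U$ for the span of the initial forms of elements of $U$.

**Lemma 3.3.** *The ring $P$ has an $\operatorname{Aut}(B)$-invariant dimension such that, with the resulting dimension on $P\rtimes Q$, we have $\dim\operatorname{gr}U=\dim U$ for all $U\le(kS)^n$.*

*Proof. Case 1: $S=B$ and $k=\mathbb Q$.* The rule $b\mapsto b-1$ defines a surjection $\operatorname{Sym}(B\otimes\mathbb Q)\to P$. The rule $b\mapsto\exp b$ embeds $\mathbb QB$ in the completed symmetric algebra and induces a left inverse of this surjection. So the filtration is separated and $P$ is a domain. We give $P$ the rank over its fraction field.

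Let $U$ have rank $d$. A nonzero minor formed from initial forms of vectors is the initial form of the corresponding minor of those vectors. Hence $\dim\operatorname{gr}U\le d$.

Conversely, take $d$ independent rows in $U$ and a $d\times d$ minor $\delta$ of least $J$-adic order. Multiply by the adjugate of that submatrix. The new matrix has rows in $U$ and contains $\delta I_d$ as a submatrix. By Cramer's rule, none of its entries has smaller order than $\delta$. The initial forms of its rows are therefore independent.

*Case 2: $S=B$ and $k=\mathbb F_p$.* Choose a basis $b_1,b_2,\dots$ of $B$ and put $x_i=b_i-1$. Then $kB=k[x_1,x_2,\dots]/(x_i^p)$ is graded by degree. This identifies $P$ with $kB$, and we transport the dimension.

Let $B_j=\langle b_1,\dots,b_j\rangle$. These subgroups form a Følner sequence. If $B'\le B_j$, then $\operatorname{gr}kB_j$ is free of rank $[B_j:B']$ over $\operatorname{gr}kB'$. By (6), vectors $u_i\in(\operatorname{gr}kB')^n$ therefore generate a $P$-module of dimension
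$$|B'|^{-1}\dim_k\sum_i(\operatorname{gr}kB')u_i.$$
This expression does not involve the basis, so the dimension is $\operatorname{Aut}(B)$-invariant.

Taking $\operatorname{gr}$ preserves the $k$-dimension of a finite-dimensional space. Since $\operatorname{gr}(U_{B_j})\subset(\operatorname{gr}U)_{B_j}$, formula (5) gives $\dim\operatorname{gr}U\ge\dim U$. For finitely many $u_i\in U$ and large $j$, we have $\sum_ikB_j\operatorname{in}(u_i)\subset\operatorname{gr}(U_{B_j})$. So (6) and continuity give the reverse inequality.

*General case.* Cases 1 and 2 give $\dim_P\operatorname{gr}(U_\Psi)=\dim_{kB}U_\Psi$ for finite $\Psi\subset Q$. For finitely many $u_i\in U_E$ we have
$$\operatorname{gr}(U_\Psi)\subset(\operatorname{gr}U)_\Psi,\qquad \sum_{q\in\Psi,\,i}Pq\operatorname{in}(u_i)\subset\operatorname{gr}(U_{\Psi E}).$$
The first inclusion and (5) give $\dim\operatorname{gr}U\ge\dim U$. The second inclusion, (6) and continuity give the reverse inequality. ∎

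## 4. Proof of Proposition 2.1

Let $A$ be a square matrix over $\mathbb ZK$ with $\varepsilon(A)$ invertible. We show that it has no $\ell^2$-kernel. Since $A$ has finite support, we may assume that $K=S\rtimes F$, with $F$ free on $t_1,\dots,t_r$.

### Two reductions

We use two published results.

* An amalgam of sofic groups over an amenable subgroup is sofic [ES2].
* If normal subgroups $K_j$ decrease to $1$ and each $K/K_j$ is sofic, then $\operatorname{rk}_{K/K_j}A\to\operatorname{rk}_KA$ for every matrix $A$ over $\mathbb ZK$ [Sc, ES1].

The group $(S/S_j)\rtimes F$ is an amalgam of the solvable groups $(S/S_j)\rtimes\langle t_i\rangle$ over $S/S_j$, so it is sofic. We may therefore assume that **$S_j=1$ for some $j$**. In particular, $S$ is solvable.

Next we use Higman's linearization. Suppose $A=A'+bu^{-1}c$, where $b$ is a column, $c$ is a row, and $u\in\{1,t_1,\dots,t_r\}$. Replace $A$ by
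$$\begin{pmatrix}A'&b\\-c&u\end{pmatrix}.$$
This preserves the dimension of the kernel and the invertibility of the augmentation. After finitely many such moves,
$$A=\sum_{i=0}^rt_iA_i,\qquad t_0=1,\quad A_i\in M_n(\mathbb ZS).$$

Put $\theta_i(s)=t_i^{-1}st_i$ and $f_i(u)=\theta_i(u)A_i$. This formula defines maps on $\ell^2(S)^n$ and on $(\mathbb QS)^n$. It also defines maps after reducing modulo $p$ or factoring out a characteristic subgroup of $S$. In each setting, call a submodule $U$ **shrunk** if
$$\dim\sum_if_iU<\dim U.$$

We will show that a nonzero kernel produces a shrunk submodule. We then transport that submodule down to $k^n$, where none can exist.

### From a kernel to a shrunk submodule

The next lemma is a form of Linnell's argument for free groups [Li]. For scalar coefficients, compare Mai–Speicher–Yin [MSY].

**Lemma 4.1.** *If $A$ has a nonzero kernel $Z\le\ell^2(K)^n$, then $\ell^2(S)^n$ has a shrunk submodule.*

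*Proof.* Write $v=\sum_{g\in F}g\,v(g)$ with $v(g)\in\ell^2(S)^n$. Then
$$(vA)(h)=\sum_if_i\big(v(ht_i^{-1})\big).$$

The space $\{v(g):v\in Z\}$ is independent of $g$ and is $S$-invariant. Let $U$ be its closure, and put $U'=\sum_if_iU$. Then $A$ restricts to a map
$$\ell^2(F;U)\to\ell^2(F;U')$$
with kernel $Z$. The source and target are Hilbert $K$-modules of dimensions $\dim U$ and $\dim U'$. It suffices to prove that the image is dense, since then $\dim U-\dim U'=\dim_KZ>0$.

Let $w\in\ell^2(F;U')$ be orthogonal to the image, and let $v\in Z$. Form the graph on $F\times\{0,1\}$ with an edge from $(g,0)$ to $(gt_i,1)$ for each $g$ and $i$. It is a tree, because contracting the edges with $i=0$ gives the Cayley tree of $F$. Give each edge the weight
$$c(g,i)=\langle f_i(v(g)),\,w(gt_i)\rangle.$$

The weights are absolutely summable, by Cauchy–Schwarz. Their sum at $(h,1)$ is $\langle(vA)(h),w(h)\rangle=0$. Their sum at $(g,0)$ is $\langle(g\,v(g))A,w\rangle=0$.

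Fix an edge, and add these vertex equations over all vertices on one side of it, with opposite signs for the two types of vertex. Every other edge cancels. So every weight is zero.

Letting $v$ vary, we obtain $w(h)\perp f_iU$ for all $h$ and $i$. Hence $w=0$. ∎

### Descent

We need to descend in two situations.

1. Take $\Lambda=\mathbb QS$ and $\hat\Lambda=\ell^2(S)$.
2. Take $\Lambda=kQ$ and $\hat\Lambda=P\rtimes Q$ as in Lemma 3.3, with $B$ invariant under the $\theta_i$. On $\hat\Lambda^n$ use the maps $\operatorname{gr}f_i$. These are $u\mapsto\theta_i(u)\bar A_i$, where $\bar A_i$ is the image of $A_i$ over $kQ$. We again call them $f_i$.

For $V\le\Lambda^n$, let $\hat V\le\hat\Lambda^n$ be the submodule it generates. This operation commutes with sums and with the $f_i$. It also preserves dimension. In situation 1 this was noted in Section 3. In situation 2 it follows from (5), since $\hat V_\Psi=P\otimes_kV_\Psi$.

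**Lemma 4.2.** *If $\hat\Lambda^n$ has a shrunk submodule, then so does $\Lambda^n$.*

*Proof.* We use an argument of Harder–Narasimhan type. Let $U\le\hat\Lambda^n$ be shrunk, and put $U'=\sum_if_iU$. For $V\le\Lambda^n$ and $0\le\lambda\le1$, set
$$a_\lambda(V)=\dim(U\cap\hat V)-\lambda\dim V,\qquad b_\lambda(V)=\dim(U'\cap\hat V)-\lambda\dim V.$$
We claim that, for $f=f_i$ and all $V,V'\le\Lambda^n$,
$$b_\lambda(V'+fV)-b_\lambda(V')\ \ge\ a_\lambda(V)-a_\lambda(V\cap f^{-1}V').\tag{7}$$

The terms involving $\lambda$ cancel by (4). Put $X=V\cap f^{-1}V'$. Applying (4) over $\Lambda$ and over $\hat\Lambda$ shows that the two modules $\hat X\subset\hat V\cap f^{-1}\hat V'$ have equal dimension. By the modular law, so do their intersections with $U$.

Now apply (4) to $U\cap\hat V$ and $U'\cap\hat V'$. Since $fU\subset U'$, we get
$$\dim\big((U'\cap\hat V')+f(U\cap\hat V)\big)-\dim(U'\cap\hat V')=\dim(U\cap\hat V)-\dim(U\cap\hat X).$$
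The first module on the left lies in $U'\cap(\hat V'+f\hat V)$. This proves (7).

The functions $\alpha(\lambda)=\sup_Va_\lambda(V)$ and $\beta(\lambda)=\sup_Vb_\lambda(V)$ are convex and Lipschitz. They satisfy
$$\alpha(0)=\dim U>\dim U'=\beta(0),\qquad\alpha(1)=\beta(1)=0.$$
So there is $\lambda\in(0,1)$ at which both are differentiable and $-\alpha'(\lambda)>-\beta'(\lambda)$.

Choose maximizing sequences $V_m$ for $a_\lambda$ and $V'_m$ for $b_\lambda$. Put $X_m=V'_m+\sum_if_iV_m$. Applying (7) once for each $i$ gives
$$b_\lambda(X_m)\ge b_\lambda(V'_m)-(r+1)\big(\alpha(\lambda)-a_\lambda(V_m)\big).$$
Thus $X_m$ is also a maximizing sequence for $b_\lambda$.

Every limit point of $-\dim V_m$ is a subgradient of $\alpha$ at $\lambda$. Hence $\dim V_m\to-\alpha'(\lambda)$, and likewise $\dim X_m\to-\beta'(\lambda)$. For large $m$,
$$\dim\sum_if_iV_m\le\dim X_m<\dim V_m.\qquad∎$$

### End of the proof

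Suppose $A$ has a nonzero kernel. By Lemmas 4.1 and 4.2, $(\mathbb QS)^n$ has a shrunk submodule. Two operations preserve the existence of a shrunk submodule $U$. In describing them we write $U'=\sum_if_iU$.

* *Reduction modulo $p$.* We have $f_i\bar U\subset\overline{U'}$, so $\bar U$ is shrunk by Lemma 3.2.
* *Factoring out a $\theta_i$-invariant subgroup $B$ as in Lemma 3.3.* We have $f_i(\operatorname{gr}U)\subset\operatorname{gr}U'$, so $\operatorname{gr}U$ is shrunk over $P\rtimes Q$. Lemma 4.2 then gives a shrunk submodule over the group algebra of $Q$.

Recall that $\gamma_{\mathbb Q}^{\,j}\gamma_k^{\,j}S=1$. Working over $\mathbb Q$, factor out the layers of the series $\gamma_{\mathbb Q}^{\,i}\gamma_k^{\,j}S$, starting from the bottom. If $k=\mathbb F_p$, now reduce modulo $p$. Then, working over $k$, factor out the layers of the series $\gamma_k^{\,i}S$.

We arrive at a subspace $U\le k^n$ with
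$$\dim\sum_iU\varepsilon(A_i)<\dim U.$$
This is impossible, because $\sum_i\varepsilon(A_i)=\varepsilon(A)$ is invertible. Proposition 2.1, and with it Theorem A, is proved. ∎

## 5. Proof of Theorem B

### A system of relations on a tree

Take the complete bipartite graph with eleven black vertices labelled $\iota\in\{1,\dots,11\}$ and ten white vertices labelled $\kappa\in\mathbb Z/10$. Let $T$ be its universal cover, with the lifted labels. Let $F$ be the deck group, which is free of finite rank.

The group $\mathbb Z/10$ acts freely on its 120 three-element subsets, so there are twelve orbits. Choose $\tau_1,\dots,\tau_{11}$ in distinct orbits, none containing $0$. The 110 sets $\tau_\iota+\kappa$ are then distinct, and $\kappa\notin\tau_\iota+\kappa$.

Let $e=jv$ be an edge of $T$, with $j$ black and $v$ white. Let $j'\ne j$ be another neighbour of $v$. The **triple of $e$ at $j'$** consists of the three edges $e_1,e_2,e_3$ joining $j'$ to its neighbours with labels in $\tau_{\iota(j)}+\kappa(v)$. We order them by a fixed ordering of the labels.

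This construction is $F$-equivariant and has two further properties.

* The triple does not contain the edge $j'v$.
* The triple determines $e$. Indeed, it determines $j'$ and the labels of $v$ and $j$.

We impose the relations
$$x_e=[[x_{e_1},x_{e_2}],x_{e_3}]\quad\text{for every edge $e$ and each of its ten triples.}\tag{8}$$

### A locally nilpotent solution

Let $\mathcal M$ be McLain's group [Mc] of integer matrices indexed by $\mathbb Q$, generated by the elementary matrices $1+E_{ab}$ with $a<b$. It is torsion-free, and $[1+E_{ac},1+E_{cb}]=1+E_{ab}$ for $a<c<b$.

Fix an edge $e_0=j_0v_0$ and root $T$ at its black end $j_0$. Declare $e_0$ **active**. Recursively, declare all edges in all triples of an active edge to be active.

By the first property of triples, every active edge goes from a black parent to a white child. The only active edge at $j_0$ is $e_0$. Consider any other black vertex $j'$, with parent $v$ and grandparent $j$. If $jv$ is active, the active edges at $j'$ are exactly the triple of $jv$ at $j'$. Otherwise there are none.

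Two things follow. Each active edge other than $e_0$ is produced exactly once. Also, since a triple determines its edge, every triple of an inactive edge contains an inactive edge.

Assign the interval $[0,1]$ to $e_0$. Whenever an active edge has been assigned an interval, assign its three consecutive thirds to the three members of each of its triples. Put $\xi_e=1+E_{ab}$ if $e$ is active with interval $[a,b]$, and put $\xi_e=1$ otherwise.

The $\xi_e$ satisfy (8). For active $e$ this is the commutator identity in $\mathcal M$. For inactive $e$ both sides are $1$.

To make the solution equivariant, put
$$x_e=(\xi_{g^{-1}e})_{g\in F}\in\prod_{g\in F}\mathcal M,\qquad N=\langle x_e: e\text{ an edge of }T\rangle.$$
The $x_e$ satisfy (8), and the shift action of $h\in F$ sends $x_e$ to $x_{he}$. Define $G=N\rtimes F$. It is finitely generated, because there are finitely many edge orbits.

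The group $N$ is torsion-free. In each coordinate, any $m$ of the $x_e$ generate a group of unitriangular matrices on at most $2m$ indices. Together they therefore generate a nilpotent group of class less than $2m$. So $N$ is locally nilpotent.

Finally, each of the eleven neighbours of $v_0$ meets an active edge, and these neighbours represent all the black orbits. Hence **every black vertex meets an edge $e$ with $x_e\ne1$.**

### The matrix

Fox calculus gives an identity
$$[[y_1,y_2],y_3]-1=\sum_{i=1}^3c_i(y_1,y_2,y_3)(y_i-1).$$
Each $c_i$ has augmentation zero, since all exponent sums of the commutator vanish.

Take the permutation $\mathbb ZF$-modules on the edges, the black vertices and the white vertices of $T$, and induce them to $G$. They become free $\mathbb ZG$-modules of ranks $110$, $11$ and $10$. Define $\mathbb ZG$-linear maps between them as follows, where $e=jv$:
$$
\begin{aligned}
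A&:\ e\mapsto e+\sum_{\text{triples of }e}\ \sum_{i=1}^3c_i(x_{e_1},x_{e_2},x_{e_3})\,e_i,\\
Y&:\ e\mapsto(x_e-1)\,j,\\
Z&:\ e\mapsto(x_e-1)\,v,\\
\partial&:\ v\mapsto\sum_{j'\sim v}j'.
\end{aligned}
$$
These are well defined because the formulas are $F$-equivariant. The matrix $A$ becomes the identity over $\mathbb ZF$.

By (8) and the Fox identity, $Y$ sends the summand of $eA$ coming from the triple at $j'$ to $(x_e-1)j'$. Summing over $j'$ gives
$$AY=Z\partial.\tag{9}$$

The right side of (9) has rank at most $10$. In suitable bases, $Y$ contains an $11\times11$ diagonal submatrix whose entries are $x_e-1$ with $x_e$ of infinite order. So $\operatorname{rk}_GY=11$. Sylvester's inequality gives
$$10\ge\operatorname{rk}_G(AY)\ge\operatorname{rk}_GA+11-110.$$
This proves part 1.

The same computation shows that $A$ is singular over every division ring containing $\Delta G$. Under the augmentation $\Delta G\to\Delta$, however, it becomes the identity. So no division ring of fractions of $\Delta G$ is universal. This proves part 3.

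### The cobordism

Put $n=110$ and $d=n-\operatorname{rk}_GA\ge1$. Let $M$ be a connected sum of copies of $S^1\times S^2$ with an epimorphism $\pi_1M\to G$. Lift $A$ to a matrix over $\mathbb Z\pi_1M$.

We use Wall's realization construction [W, Chapter 5]. In a ball in $M$, take an unlink with $0$-framed components $L_1,\dots,L_n$ and $1$-framed components $L'_1,\dots,L'_n$. Push $L'_j$ through $L_i$ by finger moves, one for each signed group element in the lift of $A_{ij}$. Attach 2-handles to $M\times[0,1]$ along the resulting link.

This gives a cobordism $X\simeq M\vee\bigvee^{2n}S^2$ over $G$, from $M$ to a 3-manifold $M'$. Its intersection form on the spheres is
$$H=\begin{pmatrix}0&A\\A^*&I\end{pmatrix},$$
which is congruent to $(-AA^*)\oplus I$. The homology coming from $M$ lies in the radical. Thus $X$ has L²-signature $d$ and ordinary signature $0$, and
$$|\rho^{(2)}(M')-\rho^{(2)}(M)|=d.$$

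With $\mathcal NG$-coefficients there is an exact sequence
$$H_2(X)\to H_2(X,M')=(\mathcal NG)^{2n}\to H_1(M')\to H_1(X)=H_1(M)\to0.$$
The first map vanishes on $H_2(M)$ and is given by $H$ on the spheres. Therefore
$$b_1^{(2)}(M')-b_1^{(2)}(M)=2n-\operatorname{rk}_GH=d.$$

The $L_i$ were never moved, so the first $n$ spheres are disjointly embedded with trivial normal bundles. Surgery on them gives a cobordism $W$ with the same boundary as $X$. The map to $BG$ extends over the trace of these surgeries. So $W$ is a cobordism over $G$ that induces the same homomorphisms on the two ends.

The surgery replaces the first $n$ 2-handles by 1-handles. The relative chain complex of $(W,M)$ is then $(\mathbb ZG)^n\to(\mathbb ZG)^n$, with matrix $\pm A^*$. Over $\mathbb ZF$ this is an isomorphism. Hence $H_*(W,M;\mathbb ZF)=0$, and duality gives $H_*(W,M';\mathbb ZF)=0$. This proves part 2. ∎

**Remark 5.1 (the hypothesis on $\Gamma$).** The preprint [O] constructs a group $H$ and elements $a,b\in\mathbb F_2H$ with $ab=1\ne ba$. Granting this, the hypothesis on $\Gamma$ in Theorem A(a) cannot be omitted, even when $N=1$.

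Put $f=1-ba$ and choose $h\in\operatorname{supp}f$. Let $\Gamma=\mathbb Z/3\wr H$, and let $p_g$ be the averaging idempotent of the copy of $\mathbb Z/3$ at $g$. Put $e=p_1\prod_g(1-p_g)$, where $g$ runs over $h^{-1}\operatorname{supp}f\setminus\{1\}$. Then $eh^{-1}fe=e$ modulo $2$, so
$$\begin{pmatrix}a\\eh^{-1}f\end{pmatrix}\begin{pmatrix}b&fe\end{pmatrix}+\begin{pmatrix}0&0\\0&1-e\end{pmatrix}\equiv I\pmod 2.$$
Lift $a,b,f$ to $\mathbb ZH$ and clear powers of $3$. The result is an integral matrix congruent to $I$ modulo $2$, with rank at most $1+\operatorname{rk}_\Gamma(1-e)<2$. So the identity map of $\Gamma$ fails (CO1) over $\mathbb F_2$.
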